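\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\hor}{Hor}
\DeclareMathOperator{\ver}{Ver}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Li}{Li}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
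\newcommand{\sh}{\mathrm{S}}

\title{Coding Teichm\"uller flow on orbit closures, with optimal tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We code the Teichm\"uller flow on an arbitrary $\GL^+(2,\RR)$-orbit closure by veering triangulations.
For every $h<1$ we identify the flow, without passing to a cover, with a suspension over a full countable shift that has approximate product structure and a roof function with a finite exponential moment of order $h$.
No pre-compact transversal achieves $h=1$.
We deduce that the affine measure is the unique measure of maximal entropy on every orbit closure, and we count closed orbits in strata with a power-saving error term.
\end{abstract}

\maketitle

\section{Introduction}

The group $g_t=\mathrm{diag}(e^t,e^{-t})$ acts on every stratum of abelian or quadratic differentials, giving the \emph{Teichm\"uller flow}.
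The natural phase spaces for this flow are the $\GL^+(2,\RR)$-orbit closures $\calM$.
Each has a complex dimension $D\geq 2$, and its unit-area locus $\calM^1$ carries a canonical probability measure $\nu$, the \emph{affine measure}.
Components of strata, with their Masur--Veech measures, are the first examples.

Bell, Delecroix, Gadre, Guti\'errez-Romo and Schleimer~\cite[Theorem~1.1]{BDGGS} use veering triangulations to present the flow on a stratum component as a suspension over a countable shift with approximate product structure.
Their roof function $\xi$ satisfies $\int e^{h\xi}\,d\mu<\infty$ for some small $h>0$.
We obtain the best possible range of exponents, on every orbit closure.

\begin{theorem}\label{t:main}
Let $\calM$ be an orbit closure and let $0<h<1$.
There is a coding by veering triangulations of the Teichm\"uller flow on $(\calM^1,\nu)$, as a suspension over a full countable shift $(\Pi^\ZZ,\mu)$, with the following properties.
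\begin{enumerate}
\item The coding is continuous, has pre-compact base, and is one-to-one over a set of full measure.
\item The measure $\mu$ has approximate product structure.
\item The roof function $\xi$ is H\"older, is bounded away from zero, and satisfies $\int e^{h\xi}\,d\mu<\infty$.
\end{enumerate}
On the other hand, every coding with pre-compact base has $\int e^{\xi}\,d\mu=\infty$.
\end{theorem}

The terminology is explained in Section~\ref{s:desires}.
The construction has two applications.

\begin{theorem}\label{t:entropy}
On every orbit closure, $\nu$ has entropy $D$ and every other flow-invariant probability measure on $\calM^1$ has smaller entropy.
\end{theorem}

\begin{theorem}\label{t:count}
Let $\calM$ be a stratum component with no regular marked points and with its poles, if any, labelled.
There is $\kappa>0$ such that the number of primitive closed orbits in $\calM^1$ of length at most $T$ is
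\[
\Li(e^{DT})+O\big(e^{(D-\kappa)T}\big),\qquad\text{where } \Li(x)=\int_2^x\frac{ds}{\log s}.
\]
\end{theorem}

An exponent close to one requires a large transversal.
The obstacle is that the veering triangulations of a surface are only partially ordered, so returns to a large transversal need not be Markov.
We keep only those triangulations for which a fixed number of rounds of flips, forwards and backwards, already certifies that the triangulation is balanced at some time.
These are totally ordered, and their first return map is Markov.
A compactness argument shows that an orbit avoiding them spends nearly all of its time in the cusp, where the optimal recurrence estimate is known.
A final recoding produces a full shift with no loss in the exponent.

\subsection{Notes and references}

Veering triangulations were introduced by Agol~\cite{Ago}; see also Gu\'eritaud~\cite{Gue}.
Balanced triangulations come from~\cite{BDGGS}, and the first half of the proof of Lemma~\ref{l:shrink} adapts the argument with broad and narrow edges given there.
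Our full flips are dual to the full splits of Hamenst\"adt~\cite{Ham11}.

For a finite cover of an abelian stratum, Avila--Gou\"ezel--Yoccoz~\cite{AGY} obtain every exponent $h<1$ for the return time to a finite union of Rauzy--Veech boxes.
Their full shift is built on a single box and has a small exponent.
Avila--Resende~\cite{AR} obtain some positive exponent for quadratic strata, again on a cover.
Hamenst\"adt gives a finite-to-one coding of strata by train tracks~\cite{Ham11}.
In~\cite{Ham25} she extends it to a countable Markov shift for any orbit closure, in order to prove exponential mixing.
Thus the existence of some symbolic model on orbit closures is known.
To our knowledge, what is new in Theorem~\ref{t:main} is the optimal exponent beyond abelian strata and, even for abelian strata, its realisation by a one-to-one coding over a full shift.
The recurrence estimate that we use is due to Eskin--Masur~\cite{EMa} and Athreya~\cite{Ath}, in the form given by Avila--Gou\"ezel~\cite{AG}.
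The last paper also separates orbits by the proportion of time they spend in a compact set.

For strata, Theorem~\ref{t:entropy} is due to Bufetov--Gurevich~\cite{BG} and Hamenst\"adt~\cite{Ham11}; the general case is stated as an expectation in the introduction of~\cite{Ham11}.
The leading term in Theorem~\ref{t:count} is due to Eskin--Mirzakhani~\cite{EMi11} and Eskin--Mirzakhani--Rafi~\cite{EMR}; see also~\cite{Ham13}.
We get the error term by running the argument of Margulis~\cite{Mar} in the coding.
We restrict to strata there because we quote~\cite{EMR} for closed orbits in the cusp.

\section{Veering triangulations}\label{s:veering}

\subsection{Strata and orbit closures}

Fix a closed oriented surface $S$ and a finite non-empty set $Z\subset S$.
Let $\widetilde\calQ$ be a stratum of marked half-translation structures on $(S,Z)$.
Let $\Mod$ be the group of mapping classes preserving the cone angles, or a finite-index subgroup if some points are labelled.
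Set $\calQ=\widetilde\calQ/\Mod$.
To treat abelian differentials, orient every edge below from left to right and regard the orientation as part of its colour.
We write $\sys(q)$ for the length of a shortest saddle connection.
A subset of $\calQ^1$ is pre-compact exactly when $\sys$ is bounded below on it.

Let $\calM\subset\calQ$ be an orbit closure, with preimage $\widetilde\calM$.
By~\cite{EMi18,EMM}, applied to a branched cover if necessary, $\widetilde\calM$ is locally a finite union of \emph{pieces} $L\otimes\CC$ in period coordinates, where $L$ is a real subspace of dimension $D$.
The pieces carry Lebesgue measures, compatible with changes of coordinates and with $\Mod$, and $\nu(E)$ is the resulting measure of $\{sq : q\in E,\ 0<s\leq1\}$.
The measure $\nu$ is invariant and ergodic for $\SL(2,\RR)$, and so also for $g_t$ by Moore's theorem.

A surface is \emph{Keane} if none of its saddle connections is horizontal or vertical.
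It is \emph{recurrent} if its orbit in $\calQ^1$ accumulates on it both as $t\to\infty$ and as $t\to-\infty$.
An orbit that visits a compact set at arbitrarily large positive and negative times is Keane.

\subsection{Veering polytope}

A triangulation $\tau$ of $(S,Z)$ with red and blue edges is \emph{veering} for a marked surface $q$ if red edges are saddle connections of positive slope, blue edges are saddle connections of negative slope, and no triangle is monochromatic.
Let $\calV_q$ be the set of these.

The sides of a triangle can be listed anti-clockwise as $e,a,b$, with $a$ blue and $b$ red, in exactly one way.
We call $e$ the \emph{wide} side; its width is the sum of the other two.
Exchanging the colours defines the \emph{tall} side.
Let $W_\tau\subset\RR^{E(\tau)}$ be cut out by the equations $z_e=z_a+z_b$, one for each triangle.
Define the open cones
\[
\hor_\tau=\{x\in W_\tau : x>0\},\qquad
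\ver_\tau=\{y\in W_\tau : y>0\text{ on red edges},\ y<0\text{ on blue edges}\}.
\]
Giving each edge $e$ the holonomy $\pm(x_e+iy_e)$ identifies $C_\tau=\hor_\tau\times\ver_\tau$ with the open set of marked surfaces for which $\tau$ is veering.
These are period coordinates.
The area is a bilinear form $\Omega(x,y)$, and $g_t(x,y)=(e^tx,e^{-t}y)$.
We put $|x|=\sum_e|x_e|$.
For $\tau,\sigma\in\calV_q$ we identify $W_\tau$ with $W_\sigma$ by the change of coordinates at $q$.

Suppose that $L\otimes\CC$ is a piece of $\widetilde\calM$ at some point of $C_\tau$.
Then it is a piece at every point of the convex set $C_\tau\cap(L\times L)$, because this condition is open and closed.
We call such a subspace $L\subset W_\tau$ a \emph{sheet}.
A compact subset of $C_\tau$ meets only finitely many sheets.

\subsection{Flips}

Let $q$ be Keane and let $\tau\in\calV_q$.
An edge is \emph{forward flippable} if it is wide in both of its triangles; a widest edge is an example.
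Its two triangles form a convex quadrilateral.
Replacing the edge by the other diagonal gives a new element of $\calV_q$, in which the new edge is tall in both of its triangles, or \emph{backward flippable}.
We write $\tau\leq\sigma$ if a sequence of forward flips leads from $\tau$ to $\sigma$.
This is a partial order, since flips decrease the total width.
Rotation by $\pi/2$ exchanges widths with heights and forward with backward, so we usually argue in one direction only.

\begin{lemma}\label{l:product}
Fix a forward flip sequence from $\tau$ to $\sigma$ in $\calV_q$.
Then $\hor_\sigma\subset\hor_\tau$ and $\ver_\tau\subset\ver_\sigma$.
The marked surfaces that admit this flip sequence are exactly those in $\hor_\sigma\times\ver_\tau$.
\end{lemma}

\begin{proof}
By induction it suffices to treat one flip, from $e$ to $e'$.
List the sides of the quadrilateral anti-clockwise as $a,b,c,d$, with $a,c$ blue and $z_e=z_a+z_b=z_c+z_d$.
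The change of coordinates is $z_{e'}=z_b-z_c$ if $e'$ is red, and $z_{e'}=z_c-z_b$ if $e'$ is blue.
If $x\in\hor_\sigma$ then $x_e=x_a+x_b>0$.
If $y\in\ver_\tau$ then $y_b>0>y_c$, so $y_{e'}$ has the correct sign.
For a surface in $C_\tau$, the new diagonal has the colour of $e'$ exactly when $x_{e'}>0$.
\end{proof}

A triangle has only one wide side.
So the quadrilateral of a forward flippable edge is untouched until that edge is flipped, and its flip commutes with all forward flips performed before it.
Let $F\tau$ be the result of flipping every forward flippable edge of $\tau$ once.
Define $B\tau$ in the same way using backward flips.
We call these \emph{full flips}.

\begin{lemma}\label{l:full}
Suppose that $n$ forward flips lead from $\tau$ to $\sigma$ in $\calV_q$.
\begin{enumerate}
\item $F\tau\leq F\sigma$ and $B\tau\leq B\sigma$.
\item $\sigma\leq F^n\tau$ and $B^n\sigma\leq\tau$.
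\item If $\tau$ and $\sigma$ share no edge, then $F\tau\leq\sigma$ and $\tau\leq B\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=1$, the other forward flippable edges of $\tau$ are still flippable in $\sigma$, so $\sigma\leq F\tau\leq F\sigma$.
Induction gives (1) and (2).
In (3), every forward flippable edge of $\tau$ is flipped along the way, and we may move these flips to the front.
\end{proof}

\subsection{Balanced triangulations}

A triangulation $\tau$ is \emph{balanced} for $(x,y)\in C_\tau$ if all of its widths are at most one, while each backward flip of $\tau$ creates an edge of width greater than one.
It is \emph{strictly balanced} if moreover all of its widths are less than one.
A backward flip creates an edge of width $x_a+x_b$, so both conditions depend on $x$ alone.
Strict balance is an open condition.
We use two facts from~\cite[Section~2]{BDGGS} about a Keane surface $q$.
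\begin{itemize}
\item[(V1)] Exactly one element of $\calV_q$ is balanced for $q$.
\item[(V2)] Along any infinite forward flip sequence in $\calV_q$ the largest width tends to zero. Along any infinite backward flip sequence the largest height tends to zero.
\end{itemize}
Let $\tau_q(t)\in\calV_q$ be the balanced triangulation of $g_tq$.
Each value of $\tau_q$ is taken on a bounded half-open interval of times, and is strictly balanced in the interior of that interval.

\begin{lemma}\label{l:chain}
If $s\leq t$ then $\tau_q(s)\leq\tau_q(t)$.
\end{lemma}

\begin{proof}
Measure widths in $q$.
Start at $\tau_q(s)$, and flip a widest edge for as long as its width exceeds $e^{-t}$.
By (V2) this stops.
At the start, each backward flip creates an edge of width greater than $e^{-t}$.
This property persists: after a flip the new edge is the tall side of both new triangles, so every other backward flippable edge has the same quadrilateral as before.
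By (V1) we end at $\tau_q(t)$.
\end{proof}

\subsection{Nesting}

We give each of the cones $\hor_\tau$ and $\ver_\tau$ its Hilbert projective metric, and write $H'\Subset H$ if $\overline{H'}-\{0\}\subset H$.
Inclusions of cones do not increase distances.
If $H'$ has finite diameter $\Delta$ in $H$, as happens when $H'\Subset H$, then the inclusion contracts distances by the factor $\tanh(\Delta/4)$; see~\cite{Bir}.
If $f_1,f_2$ are linear and positive on $H$, then $\log(f_1/f_2)$ is $1$-Lipschitz.

\begin{lemma}\label{l:shrink}
Let $q=(x,y)$ be recurrent.
The cones $\hor_{\tau_q(t)}$ shrink to the ray through $x$ as $t\to\infty$.
The cones $\ver_{\tau_q(t)}$ shrink to the ray through $y$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Choose a time $s$ at which $\tau_q(s)$ is strictly balanced.
By Lemma~\ref{l:chain}, the later balanced triangulations lie on an infinite forward flip sequence $\tau_q(s)=\tau_0,\tau_1,\dots$.
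We claim that $\hor_{\tau_n}\Subset\hor_{\tau_0}$ for some $n$.

If not, compactness gives a non-zero $z\in\bigcap_n\overline{\hor}_{\tau_n}$ that vanishes on an edge of $\tau_0$.
Call an edge \emph{null} if $z$ vanishes on it.
A flip does not increase the value of $z$, so the number of null edges is non-decreasing.
From some stage on it is constant, and then non-null edges flip to non-null edges.
At that stage, as $S$ is connected, some triangle has both a null side $a$ and a non-null side.
Its wide side is non-null, so $a$ is not flippable.
The triangle changes only when its wide side is flipped.
Then $a$ lies in a new triangle together with the new edge, which is non-null.
By induction $a$ is never flipped.
This contradicts (V2) and proves the claim.

So there is a time $s'>s$ of strict balance with $\hor_{\tau_q(s')}\Subset\hor_{\tau_q(s)}$.
All marked Keane surfaces near $q$ have the same balanced triangulations at times $s$ and $s'$, joined by the same flips.
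By recurrence there are $t_n\to\infty$ for which the pair $\hor_{\tau_q(t_n+s')}\subset\hor_{\tau_q(t_n+s)}$ is linearly isomorphic to the original pair.
Hence the nested family contains infinitely many successive inclusions that contract by one fixed factor.
\end{proof}

\section{Teichm\"uller flow}\label{s:model}

\subsection{Windows}

Fix $N\geq1$.
For $q$ Keane and $\tau\in\calV_q$, the \emph{window} of $\tau$ at $q$ is the sequence of coloured triangulations
\[
w=(B^N\tau,\dots,B\tau,\tau,F\tau,\dots,F^N\tau).
\]
We call $\tau_w=\tau$ its \emph{centre}, and regard $X_w=\hor_{F^N\tau}$ and $Y_w=\ver_{B^N\tau}$ as cones in $W_\tau$.
The colours determine which edges are flippable.
So, by Lemma~\ref{l:product}, a Keane surface in $C_\tau$ has window $w$ at $\tau$ exactly when it lies in $X_w\times Y_w$.
Up to $\Mod$ there are finitely many windows, and each has finite stabiliser.

\begin{definition}
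A window $w$ with centre $\tau$ is \emph{good} if $X_w\Subset\hor_\tau$, $Y_w\Subset\ver_\tau$, and there is $c_w>0$ such that $\tau$ is strictly balanced for every $x\in\overline{X}_w$ with $|x|=c_w$.
\end{definition}

If the window of $\tau$ at $q$ is good, it remains good when $N$ is increased.

\begin{lemma}\label{l:good}
Suppose that $q=(x,y)$ is recurrent and that $\tau$ is strictly balanced for $q$.
Let $w$ be the window of $\tau$ at $q$.
As $N\to\infty$, the cones $X_w$ and $Y_w$ shrink to the rays through $x$ and $y$.
In particular $w$ is good for all large $N$.
\end{lemma}

\begin{proof}
Given $t>0$, Lemmas~\ref{l:chain} and~\ref{l:full}(2) give $B^N\tau\leq\tau_q(-t)$ and $\tau_q(t)\leq F^N\tau$ for large $N$.
Now apply Lemma~\ref{l:shrink}, and take $c_w=|x|$.
\end{proof}

\subsection{The transversal}

Choose the constants $c_w$ invariantly under $\Mod$, and put $\ell_w(x)=|x|/c_w$.
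For a good window $w$ define
\[
\calT_w=\{(x,y)\in X_w\times Y_w : \ell_w(x)=1,\ \Omega(x,y)=1\}.
\]
This has compact closure in $C_{\tau_w}$.
The \emph{transversal} $\calT=\calT(N)$ is the image in $\calQ^1$ of the union of these sets; it is pre-compact.
By compactness there is $\epsilon_0>0$ such that, for every good $w$, all widths on $\calT_w$ lie in $[\epsilon_0,1]$ and $\tau_w$ is balanced on $g_t\calT_w$ for $|t|\leq\epsilon_0$.

For a marked Keane surface $q$, let $\calG_q\subset\calV_q$ be the set of triangulations whose window is good.
Suppose that $q$ has unit area.
An element $\tau\in\calG_q$ with window $w$ gives exactly one time $t$ with $g_tq\in\calT_w$, and then $\tau=\tau_q(t)$.
Thus, by (V1) and Lemma~\ref{l:chain}, \emph{the set $\calG_q$ is totally ordered, and its elements correspond in order to the crossings of $\calT$ by the orbit of $q$.}
Distinct crossings are at least $\epsilon_0$ apart in time.

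\begin{lemma}[Markov property]\label{l:markov}
Let $\tau<\tau'$ be consecutive in $\calG_q$, with windows $w$ and $w'$.
Then $X_{w'}\subset X_w$ and $Y_w\subset Y_{w'}$.
For every Keane surface $q'\in X_{w'}\times Y_w$, the triangulations $\tau$ and $\tau'$ are consecutive in $\calG_{q'}$, with the same windows and the same change of coordinates.
\end{lemma}

\begin{proof}
The inclusions follow from Lemmas~\ref{l:full}(1) and~\ref{l:product}; they use only that $\tau\leq\tau'$.
By Lemma~\ref{l:product}, $q'$ admits the same flip sequence from $\tau$ to $\tau'$ as $q$ does.
So it has the same change of coordinates and, by the inclusions, the same two windows.

Suppose that $\sigma\in\calG_{q'}$ satisfies $\tau<\sigma<\tau'$, and let $w''$ be its window.
Since $q\in\hor_{\tau'}\times\ver_\tau$, the surface $q$ admits the flip sequence of $q'$ from $\tau$ through $\sigma$ to $\tau'$.
The inclusions, applied at $q'$, give $q\in X_{w'}\times Y_w\subset X_{w''}\times Y_{w''}$.
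Hence $\sigma\in\calG_q$, a contradiction.
\end{proof}

\begin{lemma}\label{l:contract}
There are $n_0\geq1$ and $0<\rho<1$ with the following property.
Let $\tau_0<\dots<\tau_n$ be consecutive in $\calG_q$, with windows $w_i$.
Then $X_{w_n}$ has diameter $O(\rho^n)$ in $\hor_{\tau_0}$, and $Y_{w_0}$ has diameter $O(\rho^n)$ in $\ver_{\tau_n}$.
If $n\geq n_0$ then $X_{w_n}\Subset X_{w_0}$ and $Y_{w_0}\Subset Y_{w_n}$.
\end{lemma}

\begin{proof}
Choose an integer $k$ with $\epsilon_0e^{k\epsilon_0}>1$.
Comparing widths shows that $\tau_i$ and $\tau_{i+k}$ share no edge.
By Lemma~\ref{l:full} we get $F\tau_i\leq\tau_{i+k}$, and then $F^N\tau_i\leq\tau_{i+n_0}$ for $n_0=kN$.
Thus
\[
X_{w_{i+n_0}}\Subset\hor_{\tau_{i+n_0}}\subset X_{w_i}\Subset\hor_{\tau_i}.
\]
As there are finitely many windows up to $\Mod$, the last inclusion has uniformly bounded diameter and so contracts uniformly.
\end{proof}

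\subsection{The graph of returns}

A \emph{cell} is a pair $v=(w,L)$, where $w$ is a good window and $L\subset W_{\tau_w}$ is a sheet of $\calM$ that meets $X_w$ and $Y_w$.
Put $\ell_v=\ell_w$, $X_v=X_w\cap L$, $Y_v=Y_w\cap L$ and $\calT_v=\calT_w\cap(L\times L)$.
Up to $\Mod$ there are finitely many cells.
Let $V$ be a set of representatives, and for every cell $v$ fix a mapping class $\phi_v$ that takes it into $V$.

Let $\widehat\calT$ be the set of Keane points in the disjoint union of the $\calT_v$, for $v\in V$.
Since $\nu$-almost every surface is Keane, these points have full measure in each $\calT_v$.
The natural map $p$ sends $\widehat\calT$ onto the Keane points of $\calT\cap\calM$.
Its fibres have bounded size, because by (V1) a mapping class relating two Keane points of $\calT_v$ stabilises the centre.

Suppose that $v=(w,L)\in V$, and that the marked orbit of a Keane point $z\in\calT_v$ has its next crossing at time $r$, in $\calT_{w'}$.
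The change of coordinates carries $L$ to a sheet $L'$.
This gives a cell $v''=(w',L')$, with representative $v'\in V$.
We set
\[
R(z)=\phi_{v''}\,g_rz\in\calT_{v'}.
\]
So $R$ covers the first return map of $\calT$.
Let $\Gamma$ be the directed graph with vertex set $V$ and with one \emph{arrow} $\alpha$ from $v$ to $v'$ for each window $w'$ and change of coordinates arising in this way.
We say that $z$ \emph{follows} $\alpha$.
Let $A_\alpha$ be the linear isomorphism from the coordinates of $v'$ to those of $v$.
By Lemma~\ref{l:markov} we have $A_\alpha X_{v'}\subset X_v$ and $A_\alpha^{-1}Y_v\subset Y_{v'}$.
Moreover, a Keane point $(x,y)\in\calT_v$ follows $\alpha$ exactly when $x\in A_\alpha X_{v'}$, and then
\begin{equation}\label{e:return}
R(x,y)=\big(e^{r}A_\alpha^{-1}x,\ e^{-r}A_\alpha^{-1}y\big),\qquad r=-\log\ell_{v'}(A_\alpha^{-1}x)\geq\epsilon_0.
\end{equation}
By continuity, for non-Keane points with $x\in A_\alpha X_{v'}$ the formula still describes $\phi_{v''}g_r$, and still $r\geq\epsilon_0$.

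For a path $\gamma=\alpha_0\cdots\alpha_{n-1}$ from $v$ to $v'$, put
\[
A_\gamma=A_{\alpha_0}\cdots A_{\alpha_{n-1}},\qquad X_\gamma=A_\gamma X_{v'}\subset X_v,\qquad Y_\gamma=A_\gamma^{-1}Y_v\subset Y_{v'}.
\]
By induction, the Keane points of $\calT_v$ that follow $\gamma$ are those with $x\in X_\gamma$.
In particular some point follows $\gamma$.
So Lemma~\ref{l:contract} applies, and $X_\gamma$ and $Y_\gamma$ have diameter $O(\rho^n)$.

Let $\Sigma$ be the space of bi-infinite paths in $\Gamma$, with its shift $\sh$.
Let $\calT_\infty$ be the set of points of $\calT\cap\calM$ that return to $\calT$ at arbitrarily large positive and negative times.

\begin{proposition}\label{p:model}
There is a continuous map $\pi\colon\Sigma\to\widehat\calT$ with $R\pi=\pi\sh$.
The map $P=p\pi$ has image $\calT_\infty$ and fibres of bounded size.
If infinitely many past returns of $q\in\calT_\infty$ have a single $p$-preimage, then $q$ has a single $P$-preimage.
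\end{proposition}

\begin{proof}
Let $a=(\alpha_i)\in\Sigma$, with $\alpha_0$ starting at $v$.
By Lemma~\ref{l:contract}, the nested cones $X_{\alpha_0\cdots\alpha_n}$ intersect in a single ray, as do the cones $Y_{\alpha_{-n}\cdots\alpha_{-1}}$.
The two rays determine a point $\pi(a)\in\calT_v$, which depends continuously on $a$.
By~\eqref{e:return}, its orbit in $\calQ^1$ passes through the images of all the points $\pi(\sh^na)$, at times at least $\epsilon_0$ apart.
So $\pi(a)$ is Keane, $P(a)\in\calT_\infty$, and $R\pi=\pi\sh$.

Now let $q\in\calT_\infty$ have successive returns $q_n$, for $n\in\ZZ$.
A sequence $z_n\in p^{-1}(q_n)$ with $Rz_n=z_{n+1}$ follows a path $a$, and $z_n=\pi(\sh^na)$ because $z_n$ lies in the corresponding cones.
Thus $P^{-1}(q)$ is the inverse limit of the sets $p^{-1}(q_n)$ under $R$.
These sets are non-empty and of bounded size, and the remaining claims follow.
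\end{proof}

\section{Desired dynamics of the coding}\label{s:desires}

Let $\Pi$ be a countable set.
For a finite word $u$, let $[u]\subset\Pi^\ZZ$ be the cylinder of sequences that read $u$ starting at place zero.
We use the same notation in $\Sigma$.
As in~\cite{BDGGS}, a shift-invariant probability measure $\mu$ has \emph{approximate product structure} if
\[
\mu[uu']\asymp\mu[u]\,\mu[u'],
\]
with constants independent of the words $u$ and $u'$.
A function $\xi$ is \emph{H\"older} if there is $\rho<1$ such that $|\xi(b)-\xi(b')|=O(\rho^n)$ whenever $n\geq1$ and $b_i=b'_i$ for $|i|\leq n$.

A \emph{coding} with roof function $\xi>0$ is a map $\Psi\colon\Pi^\ZZ\to\calM^1$ with $g_{\xi(b)}\Psi(b)=\Psi(\sh b)$, for which the map
\[
\{(b,s) : 0\leq s<\xi(b)\}\to\calM^1,\qquad (b,s)\mapsto g_s\Psi(b),
\]
sends the normalisation of $\mu\times ds$ to $\nu$.
Injectivity in Theorem~\ref{t:main} refers to this second map.
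The \emph{base} is the image of $\Psi$.
These definitions, and the next proposition, apply equally with $\Sigma$ in place of $\Pi^\ZZ$.

\begin{proposition}\label{p:sharp}
A coding with pre-compact base has $\int e^\xi\,d\mu=\infty$.
\end{proposition}

\begin{proof}
Choose $\epsilon$ so that $\sys>2\epsilon$ on the base.
The set $\{\sys<\epsilon\}$ is open and non-empty in $\calM^1$, so it has positive measure.
Since $\nu$ is rotation invariant, there is $c>0$ such that, for all $T\geq0$, the surfaces having a saddle connection of height less than $\epsilon$ and width less than $\epsilon e^{-T}$ have measure at least $ce^{-T}$.
These surfaces avoid the base throughout the time interval $[0,T]$.
Hence $\int(\xi-T)_+\,d\mu\geq c'e^{-T}$ for some $c'>0$.
Multiply by $e^T$, integrate over $T\geq0$, and use $\int_0^\infty e^T(\xi-T)_+\,dT\leq e^\xi$.
\end{proof}

\section{Verifying the dynamics}\label{s:estimates}

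Implied constants may now depend on $\calM$ and $N$.
Let $\bar\nu(E)=\epsilon_0^{-1}\nu(g_{[0,\epsilon_0)}E)$ be the measure induced on $\calT\cap\calM$.
It is finite, and it is invariant and ergodic for the first return map.

\subsection{Injectivity}

Call $q\in\calM^1$ \emph{generic} if it is recurrent, a lift of $q$ lies on only one piece of $\widetilde\calM$, and every mapping class fixing the lift fixes that piece pointwise.
The last two conditions fail only on countably many proper subspaces of the pieces.
So almost every point is generic.
A generic point of $p(\calT_v)$ determines its cell up to $\Mod$.
Hence its $p$-preimages form a single $\Stab(v)$-orbit in $\calT_v$.

\begin{lemma}\label{l:injective}
For all large $N$ there is a vertex $v_0\in V$ whose stabiliser acts trivially on $\calT_{v_0}$.
For such $N$, the graph $\Gamma$ is strongly connected and $\bar\nu$-almost every point has exactly one $P$-preimage.
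\end{lemma}

\begin{proof}
Take a generic $q=(x,y)$ with a strictly balanced triangulation $\tau$, and let $L$ be its sheet.
As $N$ grows, the stabilisers of the windows $w$ of $\tau$ at $q$ form a decreasing sequence of finite groups.
This sequence is eventually constant.
By Lemma~\ref{l:good}, the limiting group preserves the rays through $x$ and $y$.
It acts by permuting coordinates, so it fixes $q$, and therefore fixes $L$ pointwise.
Let $v_0$ represent the cell $(w,L)$.

By ergodicity, almost every orbit passes through generic points of every $p(\calT_v)$, infinitely often in both directions.
This gives strong connectivity.
A generic point of $p(\calT_{v_0})$ has a single $p$-preimage, so Proposition~\ref{p:model} gives the last claim.
\end{proof}

From now on $N$ is at least this large.
Let $\mu_\Sigma$ be the ergodic probability measure on $\Sigma$ that corresponds to the normalisation of $\bar\nu$.
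Let $r(a)$ be the return time of $P(a)$, and let $r_n=\sum_{i=0}^{n-1}r\circ\sh^i$.
Then $P$ is a coding with roof function $r$, one-to-one over a set of full measure.

\subsection{Distortion}

Let $\gamma$ be a path from $v$ to $v'$.
By~\eqref{e:return}, an orbit that follows $\gamma$ and arrives with widths $x'\in X_{v'}$ takes time
\[
r_\gamma(x')=\log\frac{\ell_v(A_\gamma x')}{\ell_{v'}(x')}.
\]
By Lemma~\ref{l:product} both functionals are positive on the width cone of the centre of $v'$.
So $r_\gamma$ is $1$-Lipschitz, and its oscillation on $X_{v'}$ is uniformly bounded.
Put $\|\gamma\|=\sup_{X_{v'}}r_\gamma$.
We obtain
\begin{equation}\label{e:additive}
\|\gamma\gamma'\|=\|\gamma\|+\|\gamma'\|+O(1),
\end{equation}
and, by Lemma~\ref{l:contract},
\begin{equation}\label{e:holder}
|r_m(a)-r_m(a')|=O(\rho^n)\quad\text{if $a$ and $a'$ agree in places $0,\dots,m+n-1$.}
\end{equation}

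On the sheet $L$ of a cell $v$, write the given Lebesgue measure on $L\times L$ as $\lambda_v\times\lambda_v$.
Then $A_\gamma$ carries $\lambda_{v'}$ to $\lambda_v$.
For a cone $X\subset X_v$ put $|X|=\lambda_v(X\cap\{\ell_v\leq1\})$; this is a measure on rays.
Measure cones in $Y_v$ in the same way, using $|y|\leq1$.
By homogeneity,
\begin{equation}\label{e:jacobian}
|A_\gamma X|=\int_Xe^{-Dr_\gamma}\qquad\text{for every Borel cone }X\subset X_{v'}.
\end{equation}
Parametrise $\calT_v$ by $(x,y/\Omega(x,y))$, where $\ell_v(x)=|y|=1$.
In the coordinates $(se^tx,\ se^{-t}y/\Omega(x,y))$, Lebesgue measure is a constant multiple of $s^{2D-1}\Omega(x,y)^{-D}\,ds\,dt\,dx\,dy$.
Hence the lift of $\bar\nu$ to $\calT_v$ is a constant multiple of
\begin{equation}\label{e:density}
\Omega(x,y)^{-D}\,dx\,dy.
\end{equation}
This density is smooth and positive on the closure of $\calT_v$.

\begin{proposition}\label{p:gibbs}
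For all finite paths $\gamma$ we have $\mu_\Sigma[\gamma]\asymp e^{-D\|\gamma\|}$.
\end{proposition}

\begin{proof}
Let $\gamma$ start at $v$.
The future and the past of an element of $[\gamma]$ can be chosen independently.
So, as a set of pairs of rays, $\pi[\gamma]=X_\gamma^*\times Y_v^*$, where $X^*_\gamma\subset X_\gamma$ and where $Y_v^*\subset Y_v$ depends only on $v$.
Almost every point of $\calT_v$ follows an infinite forward path, so $|X_\gamma^*|=|X_\gamma|$.
Almost every point of $p(\calT_v)$ is generic and lies in $\calT_\infty$, so it lies in $p(X_v\times Y_v^*)$.
Thus $|Y_v^*|>0$.
Since $p$ has bounded fibres, \eqref{e:density} and~\eqref{e:jacobian} give
$\mu_\Sigma[\gamma]\asymp|X_\gamma|\,|Y_v^*|\asymp e^{-D\|\gamma\|}$.
\end{proof}

\subsection{Return times}

We first show that orbits avoiding the transversal live mostly in the cusp.

\begin{lemma}\label{l:escape}
Let $K\subset\calQ^1$ be compact and let $\theta>0$.
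There are $N_0$ and $T_0$ such that, for $N\geq N_0$ and $T\geq T_0$, every Keane orbit segment of length $T$ that misses $\calT(N)$ spends time less than $\theta T$ in $K$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $N_j\to\infty$ and $T_j\to\infty$.
Let $m_j$ be the uniform probability measure on the $j$-th segment.
Pass to a subsequence that converges, against compactly supported functions, to a measure $m$.
Then $m$ is finite and flow invariant, and $m(K)\geq\theta$.
By Poincar\'e recurrence, the support of $m$ contains a recurrent point $q$.
After moving along its orbit and choosing a lift, we may assume that $\tau=\tau_q(0)$ is strictly balanced.

By Lemma~\ref{l:good}, the window $w$ of $\tau$ at $q$ is good for some value $N'$.
Let $U\subset X_w\times Y_w$ be an open neighbourhood of $q$ in the unit-area locus, with compact closure in $C_\tau$.
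There is $t_U$ such that, for $q'\in U$, the triangulation $\tau$ can be balanced for $g_tq'$ only if $|t|\leq t_U$.
If $q'\in U$ is Keane and $N\geq N'$, then the window of $\tau$ at $q'$ is good.
So the orbit of $q'$ crosses $\calT(N)$ within time $t_U$, forwards or backwards.

Therefore, for large $j$, the $j$-th segment meets the image of $U$ only within time $t_U$ of its ends.
This image is open, so it has $m$-measure zero.
That is impossible, as $q$ lies in the support of $m$.
\end{proof}

Let $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.
For small $\delta>0$, put $\Phi=\max(1,\sys^{-1-\delta})$.
By~\cite[Lemma~6.4]{AG}, applied to the orientation cover if necessary, there is $C$ such that
\begin{equation}\label{e:drift}
\int_0^1\Phi(g_tu_sq)\,ds\leq Ce^{-(1-2\delta)t}\Phi(q)+C\qquad\text{for all $t\geq0$ and $q\in\calQ^1$.}
\end{equation}
(The function in that lemma is within a constant factor of $\Phi$.)
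The next lemma is a standard kind of consequence; compare~\cite{Ath}.

\begin{lemma}\label{l:deviation}
For every $0<h<1$ there are a compact set $K\subset\calQ^1$ and $\theta>0$ with the following property.
For each compact $K_0\subset\calQ^1$, the set of $q\in K_0$ that spend time less than $\theta T$ in $K$ during $[0,T]$ has $\nu$-measure $O(e^{-hT})$.
\end{lemma}

\begin{proof}
Choose $\delta$ with $1-2\delta>h$.
Choose $t_1\geq1$ so that $\beta=Ce^{-(1-2\delta)t_1}$ satisfies $2\beta<e^{-ht_1}$.
Put $\Lambda=(\beta+C)/(2\beta)\geq1$, and choose $\theta>0$ with $2\beta\Lambda^\theta\leq e^{-ht_1}$.
Let $K'=\{\Phi\leq C/\beta\}$ and $K=g_{[0,t_1]}u_{[0,2]}K'$.

Take independent random variables $q_0,s_1,s_2,\dots$, where $q_0$ has law $\nu$ and each $s_i$ is uniform in $[0,1]$.
Put $q_k=g_{t_1}u_{s_k}q_{k-1}$.
By~\eqref{e:drift}, the conditional expectation of $\Phi(q_{k+1})$ given the past is at most $2\beta\Phi(q_k)$ if $q_k\notin K'$, and at most $2\beta\Lambda\Phi(q_k)$ if $q_k\in K'$.
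Let $J_n$ be the number of $k<n$ with $q_k\in K'$.
Then $(2\beta)^{-n}\Lambda^{-J_n}\Phi(q_n)$ is a supermartingale, given $q_0$.
As $\Phi\geq1$,
\[
\mathbb{P}\big(J_n\leq\theta(n+1)\ \big|\ q_0\big)\leq\Lambda^{\theta(n+1)}(2\beta)^n\,\Phi(q_0)\leq\Lambda^\theta e^{-hnt_1}\Phi(q_0).
\]

Now put $q=u_sq_0$, where $s=\sum_{i\geq1}e^{-2(i-1)t_1}s_i$.
Then $q$ also has law $\nu$, and $g_{kt_1}q\in u_{[0,2]}q_k$ for every $k\geq0$.
So if $q_k\in K'$, the orbit of $q$ lies in $K$ during $[kt_1,(k+1)t_1]$.
Take $n=\lfloor T/t_1\rfloor$.
If $q$ belongs to the set in the statement, then $J_n\leq\theta(n+1)$ and $q_0$ lies in the compact set $u_{[-2,0]}K_0$.
The lemma follows.
\end{proof}

\begin{proposition}\label{p:tails}
Let $0<h<1$.
For all large $N$ we have $\sum_\alpha e^{-(D-h)\|\alpha\|}<\infty$, where the sum is over the arrows of $\Gamma$.
\end{proposition}

\begin{proof}
Choose $h'\in(h,1)$, and take $K$ and $\theta$ from Lemma~\ref{l:deviation} for $h'$.
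Let $N\geq N_0$, as in Lemma~\ref{l:escape}, and let $K_0$ be the closure of $g_{[0,\epsilon_0]}\calT$.
If a Keane point $q\in\calT$ has return time greater than $T+\epsilon_0$, then for $0<s<\epsilon_0$ the orbit of $g_sq\in K_0$ misses $\calT$ during $[0,T]$.
The two lemmas give $\mu_\Sigma(r>T)=O(e^{-h'T})$.
So $\int e^{hr}\,d\mu_\Sigma<\infty$, and we conclude by Proposition~\ref{p:gibbs}.
\end{proof}

\subsection{Countable shift}

It remains to replace $\Sigma$ by a full shift.
Inducing on one vertex could lose most of the exponent.
Instead we cut paths where they leave a fixed loop.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The last assertion is Proposition~\ref{p:sharp}.
For the rest, fix $N$ as in Proposition~\ref{p:tails}.
By Proposition~\ref{p:sharp} the function $r$ is unbounded, so $\Gamma$ has infinitely many arrows.
Choose a closed path $c=c_0\cdots c_{d-1}$ that visits every vertex, with indices taken modulo $d$.
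Choose an arrow $\alpha^*$ that does not occur in $c$, and let $v^*$ be its terminal vertex.
For each vertex $v$ choose an index $j(v)$ such that $c_{j(v)}$ starts at $v$.

Let $\Pi$ be the set of triples $(n,j,\alpha)$, where $n\geq0$, $j\in\ZZ/d\ZZ$, and $\alpha\neq c_j$ is an arrow with the same initial vertex as $c_j$.
A vertex $v$ and a letter $(n,j,\alpha)$ determine the \emph{block}
\[
c_{j(v)}\,c_{j(v)+1}\cdots c_{j(v)+m-1}\,\alpha,\qquad\text{where } nd\leq m<(n+1)d\ \text{ and }\ j(v)+m\equiv j.
\]
The terminal vertex of the block depends only on the letter.
So a vertex $v$ and a word $u$ determine, by concatenating blocks, a path $\gamma(v,u)$.
Likewise a sequence $b\in\Pi^\ZZ$ determines a path $\iota(b)\in\Sigma$ in which the block of $b_0$ starts at place zero.
Put $\Psi=P\iota$, and let $\xi(b)$ be the sum of $r$ along the block of $b_0$.
Then $\Psi$ is continuous and its image lies in $\calT$.
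Also $\xi\geq\epsilon_0$, and $\xi$ is H\"older by~\eqref{e:holder}.

A forward path that contains $\alpha^*$ begins with exactly one block, and this block determines its letter.
The arrow $\alpha^*$ can occur in a block only at the end.
So a path containing $\alpha^*$ infinitely often in both directions has a unique decomposition into blocks.
Almost every path is of this kind.
Let $\Sigma'$ be the set of such paths in which a block starts at place zero.
Over $\Sigma'$ the map $\iota$ is a bijection, and it conjugates the shift to the first return map of $\Sigma'$.
Let $\mu$ correspond to the normalised restriction of $\mu_\Sigma$ to $\Sigma'$.
Then $\mu$ is shift invariant and $\Psi$ is a coding, one-to-one over a set of full measure.
This proves (1).

For a fixed word $u$, any two of the paths $\gamma(v,u)$ differ by an initial segment of fewer than $d$ arrows of $c$.
So $\|\gamma(v,u)\|=\|u\|+O(1)$, where $\|u\|=\|\gamma(v^*,u)\|$.
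By~\eqref{e:additive} it follows that $\|uu'\|=\|u\|+\|u'\|+O(1)$.
Since a block starts after each occurrence of $\alpha^*$,
\[
\mu_\Sigma[\alpha^*\gamma(v^*,u)]\ \leq\ \mu_\Sigma(\Sigma')\,\mu[u]\ \leq\ \sum_{v\in V}\mu_\Sigma[\gamma(v,u)].
\]
By Proposition~\ref{p:gibbs} we get $\mu[u]\asymp e^{-D\|u\|}$, which proves (2).

Finally, $\|(n,j,\alpha)\|\geq n\epsilon_0+\|\alpha\|$.
So $\int e^{h\xi}\,d\mu$ is at most a constant times
\[
d\ \sum_{n\geq0}e^{-(D-h)n\epsilon_0}\ \sum_\alpha e^{-(D-h)\|\alpha\|}.
\]
This is finite by Proposition~\ref{p:tails}, which proves (3).
\end{proof}

\section{Applications}

\subsection{Entropy}

We use the usual relative entropy argument for Gibbs measures.

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
By the ergodic decomposition, it suffices to consider an ergodic measure $m$.
Almost every point is recurrent for $m$.
By Lemma~\ref{l:good} and ergodicity, for large $N$ almost every orbit crosses $\calT_\infty$.
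Spread the induced probability measure on $\calT_\infty$ uniformly over the finite fibres of $P$.
This gives a shift-invariant probability measure $m'$ on $\Sigma$ with $\bar r=\int r\,dm'<\infty$.
Finite extensions preserve entropy, so Abramov's formula gives $\ent(m')=\bar r\,\ent(m)$.

Let $H_n$ be the $m'$-entropy of the partition into cylinders of length $n$.
By Proposition~\ref{p:gibbs}, summing over paths of length $n$,
\[
H_n\leq-\sum_\gamma m'[\gamma]\log\mu_\Sigma[\gamma]=nD\bar r+O(1).
\]
In particular $H_1$ is finite, so $\ent(m')=\lim H_n/n=\inf H_n/n$.
Thus $\ent(m)\leq D$.
For $m=\nu$ the displayed inequality is an equality, so $\ent(\nu)=D$.

Suppose that $\ent(m)=D$.
Then $H_n\geq nD\bar r$, so the sums $\sum_\gamma m'[\gamma]\log(m'[\gamma]/\mu_\Sigma[\gamma])$ are bounded independently of $n$.
By shift invariance the same holds for centred cylinders.
The martingale of densities of $m'$ with respect to $\mu_\Sigma$ is then bounded in $L\log L$, hence uniformly integrable.
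So $m'\ll\mu_\Sigma$ and $m\ll\nu$.
By ergodicity $m=\nu$.
\end{proof}

\subsection{Closed orbits}

Let $\calM$ be as in Theorem~\ref{t:count}.
We need two further results.
\begin{itemize}
\item[(E1)] There is a compact set $K\subset\calM^1$ such that only $O(e^{(D-1/4)T})$ closed orbits of length at most $T$ spend at least half of their time outside $K$.
This is~\cite[Theorem~1.5]{EMR} with $j=1$; the bound passes to finite covers.
\item[(E2)] There is $\kappa_1>0$ such that, for real functions $f$ and $t\geq0$,
\[
\int f\cdot(f\circ g_t)\,d\nu=\Big(\int f\,d\nu\Big)^2+O\big(e^{-\kappa_1t}(\|f\|_2+\|\partial f\|_2)^2\big),
\]
where $\partial$ is the derivative along rotations.
This follows from the spectral gap~\cite{AGY,AR,AG} and~\cite{Rat}.
\end{itemize}
Fix $N$ so large that Lemma~\ref{l:escape} holds for this $K$ with $\theta=1/2$, and Proposition~\ref{p:tails} holds with $h=1/2$.
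Each chart now has a single sheet.
So every fibre of $p$ is a $\Stab(v)$-orbit, and every Keane point of $p(\calT_{v_0})$ has a single preimage.

\begin{lemma}\label{l:avoid}
There is $0<\epsilon<1/4$ such that $\sum e^{-(D-\epsilon)\|\gamma\|}$ is finite, where the sum is over the paths having no interior vertex equal to $v_0$.
Moreover, only $O(e^{(D-\epsilon)T})$ closed orbits of length at most $T$ miss $p(\calT_{v_0})$.
\end{lemma}

\begin{proof}
Let $G_n(s)$ be the sum of $e^{-(D-s)\|\gamma\|}$ over such paths with $n$ arrows.
By Proposition~\ref{p:gibbs} and strong connectivity, conditionally on any finite path, the probability of visiting $v_0$ in the next $|V|$ steps is bounded below.
So $G_n(0)$ decays exponentially.
By Proposition~\ref{p:tails} and~\eqref{e:additive}, $G_n(1/2)$ grows at most exponentially.
H\"older's inequality gives $G_n(\epsilon)\leq G_n(0)^{1-2\epsilon}G_n(1/2)^{2\epsilon}$, which is summable for small $\epsilon$.

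A closed orbit that misses $\calT$ is counted by (E1); to see this, apply Lemma~\ref{l:escape} to many periods.
Suppose instead that a closed orbit of length at most $T$ passes through $p(z)$, with $z\in\calT_v$, but misses $p(\calT_{v_0})$.
During one period $z$ follows a path $\gamma$ that avoids $v_0$, with $\|\gamma\|\leq T+O(1)$.
It arrives at $\phi z$ for some $\phi\in\Stab(v)$.
The pair $(\gamma,\phi)$ determines the pseudo-Anosov mapping class of the orbit, and so determines the orbit (up to sign in the abelian case).
By the first part there are $O(e^{(D-\epsilon)T})$ such pairs.
\end{proof}

Let $\Pi_0$ be the set of first return loops at $v_0$.
By Proposition~\ref{p:model}, $\Pi_0^\ZZ$ is identified with the set of points that return to $p(\calT_{v_0})$ infinitely often in both directions.
Let $\zeta$ be the return time, with Birkhoff sums $\zeta_n$.
Then $\int\zeta\,d\bar\nu=1$, and $\zeta\in L^2(\bar\nu)$ by Lemma~\ref{l:avoid}.
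Define
\[
\mathrm{Per}(T)=\{(a,n) : a\in\Pi_0^\ZZ,\ n\geq1,\ \sh^na=a,\ \zeta_n(a)\leq T\}.
\]
A \emph{$k$-cylinder} is a subset $J\subset\Pi_0^\ZZ$ obtained by fixing the letters $a_{-k},\dots,a_k$.
Let $M_J(T)$ be the number of $(a,n)\in\mathrm{Per}(T)$ with $a\in J$.

\begin{lemma}\label{l:local}
There is $\kappa_2>0$ such that, uniformly in large $k$, in $k$-cylinders $J$ and in $T\geq1$,
\[
M_J(T)=\big(1+O(\eta)\big)\,\bar\nu(J)\,\frac{e^{DT}}{D}+O\Big(\frac{e^{(D-\kappa_2)T}}{\eta^2\,\bar\nu(J)}\Big),\qquad\text{where }\eta=\rho^k.
\]
\end{lemma}

\begin{proof}
Up to a null set, $J$ is the product of $X=X_{a_0\cdots a_k}$ and $Y=Y_{a_{-k}\cdots a_{-1}}$, which are convex and have diameter $O(\eta)$.
Let $E=g_{[0,\eta]}J$.
In the coordinates $(x,y,t)$ used for~\eqref{e:density}, this is a convex subset of a fixed compact set.
So a rotation by a small angle $\delta$ changes $E$ by a set of measure $O(\delta)$, uniformly in $J$.
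Let $f$ be the average of the indicator of $E$ over rotations by angles in $[0,\delta]$.
Then $\|f-1_E\|_1=O(\delta)$ and $\|\partial f\|_2=O(1/\delta)$.
Taking $\delta=e^{-\kappa_1t/3}$ in (E2) gives $\nu(E\cap g_{-t}E)=\nu(E)^2+O(e^{-\kappa_2t})$, with $\kappa_2=\min(1,\kappa_1/3)$.
Hence
\[
I(T)=\int_\eta^Te^{Dt}\,\nu(E\cap g_{-t}E)\,dt=\eta^2\,\bar\nu(J)^2\,\frac{e^{DT}}{D}+O\big(e^{(D-\kappa_2)T}\big).
\]

We now compute $I(T)$ symbolically.
We may assume that $2\eta<\epsilon_0$.
For $t\geq\eta$,
\[
\nu(E\cap g_{-t}E)=\sum_{n\geq1}\int_{J\cap\sh^{-n}J}\big(\eta-|t-\zeta_n|\big)_+\,d\bar\nu .
\]
The set $J\cap\sh^{-n}J$ is a disjoint union of cylinders $J_{a,n}$, one for each $a\in J$ with $\sh^na=a$, obtained by fixing $a_{-k},\dots,a_{n+k}$.
On $J_{a,n}$ we have $\zeta_n=\zeta_n(a)+O(\eta)$, by~\eqref{e:holder}.
Also $J_{a,n}$ is the product of $A_{a_0\cdots a_{n-1}}X$ and $Y$.
So \eqref{e:jacobian} and~\eqref{e:density} give
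\[
\bar\nu(J_{a,n})=\big(1+O(\eta)\big)\,e^{-D\zeta_n(a)}\,\bar\nu(J).
\]
Thus each pair $(a,n)$ contributes $(1+O(\eta))\,\eta^2\bar\nu(J)$ to the integral, from times within $O(\eta)$ of $\zeta_n(a)$.
It follows that $\eta^2\bar\nu(J)M_J(T)$ lies between $(1-O(\eta))\,I(T-O(\eta))$ and $(1+O(\eta))\,I(T+O(\eta))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
By Lemma~\ref{l:avoid} we need only count the primitive closed orbits $\calO$ that meet $p(\calT_{v_0})$.
Writing $|\calO|$ for the length, we have
\[
\Theta(T)=\sum_{(a,n)\in\mathrm{Per}(T)}\zeta(a)=\sum_\calO|\calO|\,\Big\lfloor\frac{T}{|\calO|}\Big\rfloor .
\]
We record two bounds for words $\gamma$ in the alphabet $\Pi_0$.
First, the cylinders with $j\leq\|\gamma\|<j+1$ have measure $\asymp e^{-Dj}$, and they have bounded overlap because $\zeta\geq\epsilon_0$.
So $O(e^{DT})$ words have $\|\gamma\|\leq T$.
Second, by Lemma~\ref{l:avoid} and~\eqref{e:additive}, there is $c_1>0$ such that the sum of $e^{-(D-\epsilon)\|\gamma\|}$ over words with at most $2k+1$ letters is $O(e^{c_1k})$.

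Put $c_2=(c_1+2)/\epsilon$.
Call a $k$-cylinder \emph{short} if its word $\gamma$ has $\|\gamma\|\leq c_2k$, and \emph{long} otherwise.
By the second bound, the long cylinders have total measure $O(e^{-2k})$.
By Cauchy--Schwarz, the integral of $\zeta$ over them is $O(e^{-k})$.

Consider the pairs $(a,n)\in\mathrm{Per}(T)$ with $a$ in a long cylinder; each has weight $\zeta(a)\leq T$.
By the second bound, $O(e^{c_1k}e^{(D-\epsilon)T})$ of them have $n\leq2k$.
If $n>2k$ and $a\in J$, then $a_{-k}\cdots a_{n-k-1}$ begins with the word $\gamma$ of $J$.
By the first bound there are $O(e^{D(T-\|\gamma\|)})=O(e^{DT}\bar\nu(J))$ ways to complete it.
This accounts for $O(e^{DT}e^{-2k})$ further pairs.

On a short cylinder $J$ we have $1/\bar\nu(J)=O(e^{Dc_2k})$, and $\zeta$ equals its mean up to a factor $1+O(\rho^k)$.
Multiply Lemma~\ref{l:local} by this mean and sum over the short cylinders, using $\int\zeta\,d\bar\nu=1$.
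Altogether,
\[
e^{-DT}\,\Theta(T)=\frac1D+O\Big(\rho^k+Te^{-k}+Te^{c_1k-\epsilon T}+\rho^{-2k}e^{2Dc_2k-\kappa_2T}\Big).
\]
Take $k=\lfloor c_3T\rfloor$ with $c_3>0$ small.
Then the error is $O(e^{-\kappa T})$ for some $0<\kappa<\epsilon$.

By the first bound, orbits of length at most $T/2$ contribute $O(Te^{DT/2})$ to $\Theta(T)$.
Therefore
\[
\sum_{|\calO|\leq T}|\calO|=\frac{e^{DT}}{D}+O\big(e^{(D-\kappa)T}\big),
\]
and summation by parts gives the theorem.
\end{proof}

\end{document}
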